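\documentclass{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb, mathrsfs, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\scrA}{\mathscr{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\title[Khintchine's theorem with variable shifts]{Khintchine's theorem for inhomogeneous simultaneous approximation with Lipschitz and Sobolev shifts}
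\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inhomogeneous Khintchine theorem in dimension two holds without monotonicity. Kim proved this under a polynomial decay condition, and Allen, Hauke-Treuer and Ram\'irez proved it in general. We show that the shift may depend both on the denominator and on the point being approximated. For uniformly Lipschitz shifts and arbitrary $\psi$, we count the solutions with a square-root error term, up to logarithms. The zero--full law holds when the gradients of the shifts are bounded in $L^p$ for some $p>1$, and it fails for $p=1$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\psi:\N\to\R_{\geq0}$ and $\y\in\R^m$, and write $\|\cdot\|$ for the distance to $\Z^m$ in the maximum norm. For monotonic $\psi$, Khintchine's theorem \cite{Khi26} and its inhomogeneous versions \cite{Szu58, Sch64} say that
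$$\scrA_{1,m}(\psi,\y):=\{\x\in[0,1)^m:\|q\x-\y\|<\psi(q)\text{ for infinitely many }q\in\N\}$$
is null when $\sum\psi(q)^m$ converges and has full measure otherwise.

Monotonicity is needed when $m=1$ \cite{DS41, Ram17}. It is not needed when $m\geq3$, or when $m=2$ and $\y=\mathbf0$; see \cite{Gal65, Yu21}. The remaining case was conjectured by Allen and Ram\'irez \cite{AR23}. Kim \cite{Kim26} proved it for $\psi(q)=O(q^{-\delta})$ with $\delta>0$, and Allen, Hauke-Treuer and Ram\'irez \cite{AHR26} then removed the decay condition.

\begin{theorem*}[Allen--Hauke-Treuer--Ram\'irez]
For every $\psi:\N\to\R_{\geq0}$ with $\sum\psi(q)^2=\infty$ and every $\y\in\R^2$, the set $\scrA_{1,2}(\psi,\y)$ has full measure.
\end{theorem*}

There are two established ways of letting the shift vary. It may depend on $q$, which gives the \emph{moving target} problem. This is treated for $m\geq3$ in \cite{AR23, HR}, conjectured for $m=2$ in \cite{AR23}, and studied for $m=1$ in \cite{MR25}. The shift may also depend on $\x$. Badziahin, Beresnevich and Velani \cite{BBV13} allow a $C^2$ shift in dual approximation with monotonic $\psi$, and Kleinbock and Zheng \cite{KZ22} allow a Lipschitz shift for the iterates of an expanding map.

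We allow both kinds of dependence at once. For a sequence $Y=(\y_q)_{q\in\N}$ of maps $\y_q:[0,1]^2\to\R^2$, let
$$\scrA_{1,2}(\psi,Y):=\{\x\in[0,1)^2:\|q\x-\y_q(\x)\|<\psi(q)\text{ for infinitely many }q\in\N\}.$$
No relation between the different maps $\y_q$ is assumed.

\begin{theorem}\label{thm:main}
Suppose that the maps $\y_q$ have a common Lipschitz constant. Let $\psi:\N\to[0,\frac12]$ be arbitrary and put $\Psi(X)=4\sum_{q\leq X}\psi(q)^2$. Then, for almost every $\x\in[0,1)^2$,
$$\#\{q\leq X:\|q\x-\y_q(\x)\|<\psi(q)\}=\Psi(X)+O\left(1+\Psi(X)^{\frac12}\log^4(2+\Psi(X))\right),$$
where the implied constant may depend on $\x$ but not on $X$.
\end{theorem}

Constant maps give the theorems of \cite{Kim26, AHR26} and their moving target version. Linear maps give the same count for $\|(qI+B_q)\x\|<\psi(q)$, where $(B_q)$ is any bounded sequence of real matrices. The exponent $\frac12$ cannot be lowered. Indeed, if $\y_q=(\frac14,\frac14)$ and $\psi$ equals $\frac14$ on the powers of two and $0$ elsewhere, the events being counted are independent and the law of the iterated logarithm applies.

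For the zero--full law, much less regularity suffices.

\begin{theorem}\label{thm:sobolev}
Let $p>1$, and suppose that $\y_q\in W^{1,p}((0,1)^2;\R^2)$ with $\sup_q\|\nabla\y_q\|_{L^p}<\infty$. For every $\psi:\N\to\R_{\geq0}$,
$$|\scrA_{1,2}(\psi,Y)|=\begin{cases}0&\text{if }\sum\psi(q)^2<\infty,\\1&\text{if }\sum\psi(q)^2=\infty.\end{cases}$$
\end{theorem}

The range $p>1$ is optimal, and the uniformity in $q$ is necessary.

\begin{theorem}\label{thm:sharp}
There exist $\psi$ and $Y$ with $\sum\psi(q)^2=\infty$ and $|\scrA_{1,2}(\psi,Y)|=0$ satisfying any one of the following conditions.
\begin{enumerate}
\item[(a)] $\y_q\in W^{1,1}$ and $\|\nabla\y_q\|_{L^1}\to0$.
\item[(b)] $\y_q$ is $L_q$-Lipschitz, for any prescribed positive sequence $L_q\to\infty$.
\item[(c)] $|\y_q(\x)-\y_q(\x')|\leq|\x-\x'|^{1/2}$ for all $q,\x,\x'$.
\end{enumerate}
\end{theorem}

We do not decide whether a uniform H\"older condition with exponent in $(\frac12,1)$ suffices, and we have not optimized the logarithm in Theorem \ref{thm:main}.

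As in \cite{Gal65, Kim26, AHR26}, we delete part of each approximation set before taking a second moment. Those papers select the deleted part by a coprimality condition adapted to $\y$, and no such condition is available here. Instead, we attach to each pair $q<r$ a fraction $k/l$ close to $r/q$. Large overlaps occur only when $|kq-lr|\ll k$. If $k$ is small, a count of $4$-cycles in the manner of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54} shows that these overlaps lie in few boxes, which we delete. If $k$ is large, they force multiplicative relations between difference quotients of the maps $q\x-\y_q(\x)$, and exponential sum estimates show that such relations are rare.

\vspace{0.3cm}
\noindent\textbf{Notation.} We use $|\cdot|$ for the maximum norm and for Lebesgue measure. We put $\T=\R/\Z$, $e(z)=e^{2\pi iz}$ and $z^+=\max\{z,0\}$. The notation $z\sim Z$ means $Z\leq z<2Z$, and $f\ll g$ means $f\leq Cg$ for a constant $C$. In Section \ref{sec:main}, constants depend only on the common Lipschitz constant $L\geq1$.

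\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

It suffices to work on a square of side $\frac12$. Reflecting the maps $\y_q$ in its sides, we may assume that they are $\Z^2$-periodic and $L$-Lipschitz on $\R^2$. We may also discard finitely many denominators, so all denominators below are large in terms of $L$. Put
$$F_q(\x):=q\x-\y_q(\x),\quad A_q:=\{\x\in\T^2:\|F_q(\x)\|<\psi(q)\},\quad m_q:=4\psi(q)^2.$$

\begin{lemma}\label{lem:size}
Let $\Phi(\x)=n\x-\y(\x)$, where $n\in\Z\setminus\{0\}$ and $\y$ is periodic and $\kappa$-Lipschitz with $2\kappa\leq|n|$. Then $\Phi$ is a bijection of $\R^2$ that multiplies measures by a factor between $(|n|-\kappa)^2$ and $(|n|+\kappa)^2$. For every integrable $h\geq0$ on $\T^2$,
$$\int_{\T^2}h(\Phi(\x))\,d\x=\left(1+O(\kappa/|n|)\right)\int_{\T^2}h.$$
In particular, $|A_q|=m_q(1+O(1/q))$.
\end{lemma}
\begin{proof}
Bijectivity follows from the contraction principle. Distances are multiplied by a factor between $|n|-\kappa$ and $|n|+\kappa$, which gives the claim about measures. Finally, $\Phi([0,1)^2)$ is a fundamental domain for $n\Z^2$, so the integral of $h$ over it is $n^2\int_{\T^2}h$.
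\end{proof}

For each $q<r$, use Dirichlet's theorem to fix coprime positive integers $k,l$ with
\begin{equation}\label{eq:dirichlet}
l\leq\max\left\{1,\frac q{4\sqrt r}\right\},\qquad J:=|kq-lr|<\min\{q,4\sqrt r\}.
\end{equation}
Then $l\leq k\asymp lr/q\ll\sqrt r+r/q$. Put $\Phi=\Phi_{q,r}:=kF_q-lF_r$. This map differs from $(kq-lr)\x$ by a periodic $2Lk$-Lipschitz map.

Let $\eta$ be either $0$ or $\eta_0:=C_0(k+J)/r$, where $C_0$ is a large constant, and define
$$(a,b):=\begin{cases}(\psi(q)+\eta,\ \psi(r))&\text{if }\psi(r)/r\leq\psi(q)/q,\\(\psi(q),\ \psi(r)+\eta r/q)&\text{otherwise.}\end{cases}$$
Let $f_a$ be the $1$-periodization of $1_{(-a,a)}$, and let $\gamma$ be the $1$-periodization of $\frac1{kl}1_{(-ka,ka)}*1_{(-lb,lb)}$. Since $\gcd(k,l)=1$,
\begin{equation}\label{eq:gamma}
\int_0^1f_a(u+ls)f_b(w+ks)\,ds=\sum_{n\in\Z}\hat f_a(nk)\hat f_b(nl)e(n(ku-lw))=\gamma(ku-lw).
\end{equation}
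The function $\gamma$ has mean $4ab$ and is supported on $\|z\|\leq ka+lb$. Moreover,
\begin{equation}\label{eq:theta}
\theta:=\sup|\gamma-4ab|\ll\min\left\{\frac al,\frac bk,\frac1{kl}\right\}.
\end{equation}
The last bound comes from the Fourier series. The first two hold because the periodization of a nonnegative unimodal function differs from its integral by at most a constant times its maximum. We put
$$\Gamma(z_1,z_2):=\gamma(z_1)\gamma(z_2),\qquad D_{q,r}:=\int_{\T^2}\Gamma(\Phi(\x))\,d\x-16a^2b^2.$$

\begin{lemma}\label{lem:overlap}
With $\eta=\eta_0$, we have $|A_q\cap A_r|\leq(1+O(1/q))(16a^2b^2+D_{q,r})$.
\end{lemma}
\begin{proof}
Let $\s\in[0,1]^2$. If $\psi(r)/r\leq\psi(q)/q$, put $G_\s(\x)=F_r^{-1}(F_r(\x)+k\s)$. Then $r(G_\s(\x)-\x)=k\s+O(k/r)$, and so
$$F_q(G_\s(\x))=F_q(\x)+l\s+O((k+J)/r).$$
Otherwise put $G_\s(\x)=F_q^{-1}(F_q(\x)+l\s)$, which in the same way gives
$$F_r(G_\s(\x))=F_r(\x)+k\s+O((k+J)/q).$$
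In both cases, if $C_0$ is large, $G_\s(\x)\in A_q\cap A_r$ implies $\|F_q(\x)+l\s\|<a$ and $\|F_r(\x)+k\s\|<b$. By Lemma \ref{lem:size}, $G_\s$ is a bijection of $\T^2$ that changes measures by a factor $1+O(1/q)$. Integrate over $\x$ and $\s$ and use \eqref{eq:gamma}.
\end{proof}

We sum this estimate over blocks. A \emph{block} is a set $\cQ$ of integers $q\sim Q$, where $Q$ is a power of two, together with a number $\sigma\in(0,\frac12]$ such that $\psi\leq\sigma$ on $\cQ$. Through Lemma \ref{lem:key}, fix two blocks $(\cQ,\sigma)$ and $(\cR,\sigma')$ at scales $Q\leq R$, either identical or disjoint. A \emph{pair} means $(q,r)\in\cQ\times\cR$ with $q<r$. Put
\begin{gather*}
N=\#\cQ+\#\cR,\qquad V=\sigma^2\#\cQ+\sigma'^2\#\cR,\qquad\Delta=\max\{R/Q,\sigma/\sigma',\sigma'/\sigma\},\\
\omega=\min\{\sigma',\sigma R/Q\},\qquad\Lambda=\min\{1/\sigma,\sqrt R\}.
\end{gather*}
Fix $K\geq\Delta(2+V)$, and write $f\lesssim g$ for $f\leq K^{O(1)}g$. Thus $\sigma^2N\lesssim V$, $N\leq2R$ and $N\lesssim\Lambda^2$. Since $\eta\ll r^{-1/2}+q^{-1}$, the definitions and \eqref{eq:theta} give
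\begin{equation}\label{eq:radii}
0\leq ab-\psi(q)\psi(r)\ll\frac\omega{\sqrt R}+\frac{\psi(r)}q,\quad\theta\ll\frac\omega k,\quad a,b\lesssim\frac1\Lambda,\quad ab\lesssim\frac\sigma\Lambda.
\end{equation}

A pair has \emph{type} $(H,T)$, where $H,T\geq1$ are powers of two, if $k\sim H$ and $1+J/(4Lk)\sim T$. Lemma \ref{lem:size} applies to $\Phi$ when $T\geq2$, with relative error $O(1/T)$. Setting $N_0=\min\{\#\cQ,(Q/R)\#\cR\}$, we have
\begin{equation}\label{eq:count}
\#\{\text{pairs of type }(H,T)\}\ll H^2TN_0,\quad\#\{\text{pairs}\}\leq RN_0,\quad\omega^2N_0\leq\frac V\Delta.
\end{equation}
For the first bound, there are $O(H^2Q/R)$ choices of $(k,l)$. Each leaves $O(T)$ values of $q$ for a given $r$, and $O(TR/Q)$ values of $r$ for a given $q$. The second bound uses $\#\cQ\leq Q$ and $\#\cR\leq R$. The third holds because $\omega^2N_0$ is at most each of $\sigma'^2(Q/R)\#\cR$, $\sigma'^2\#\cQ$ and $\sigma\sigma'\#\cR$.

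These estimates control each type, but the number of types is not bounded in terms of $V$. The next two lemmas provide the missing saving when $T=1$.

\begin{lemma}\label{lem:small}
There is a constant $C_1$ such that, for $K^{C_1}\leq H\leq\Lambda^{1/10}$,
$$\sum_{r\in\cR}\Big|A_r\cap\bigcup_{q:\,(q,r)\text{ has type }(H,1)}A_q\Big|\lesssim VH^{-1/5}.$$
\end{lemma}
\begin{proof}
Call the points of $F_n^{-1}(\Z^2)$ the \emph{centers} of $n$. The set $A_n$ is covered by the boxes of radius $2\psi(n)/n$ around them. A \emph{contact} for a pair $(q,r)$ of type $(H,1)$ consists of a center $\bu$ of $q$ and a center $\bw$ of $r$ with
$$|\bu-\bw|\leq\delta:=\frac{2\sigma}Q+\frac{2\sigma'}R\lesssim\frac1{\Lambda R}.$$
Each box of $A_r$ has area $\lesssim\sigma^2/R^2$. So it suffices to show that the number of $(r,\bw)$ with $\bw\in[0,1)^2$ that occur in a contact is $\lesssim NR^2H^{-1/5}$.

Divide the pairs of type $(H,1)$ into classes according to the interval $[P,P+H/R^2)$, with $P\in(H/R^2)\Z$, that contains $k/r$. Within a class,
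\begin{equation}\label{eq:class}
P\asymp H/R,\qquad|rP-k|\ll H/R,\qquad|qP-l|\ll H/R.
\end{equation}
As $R\geq H^{20}$, it follows that within a class $r$ determines $k$, and each $k$ comes from $O(1)$ values of $r$. The same holds for $q$ and $l$. If the class involves $n_1$ values of $q$ and $n_2$ values of $r$, then $n_1\ll H$. By \eqref{eq:class}, each integer occurs in $\lesssim H$ classes, so the sum of $n_1+n_2$ over all classes is $\lesssim NH$.

Fix a class and a square $I$ of side $P/2$. For each $(r,\bw)$ with $\bw\in I$ that occurs in a contact of this class, choose one such contact and draw an edge from its $q$ to $r$. This gives a bipartite multigraph with parts of sizes $n_1$ and $n_2$.

If $\bw,\bw'\in I$ are centers of $r$, then $\bj=F_r(\bw')-F_r(\bw)$ is an integer vector with $|\bj|<k$, and \eqref{eq:class} gives
$$\frac{\bw'-\bw}P=\frac{\bj}k+O(1/Q).$$
Similarly, centers $\bu,\bu'$ of $q$ within $\delta$ of $I$ satisfy $(\bu'-\bu)/P=\bi/l+O(1/Q)$ with $\bi\in\Z^2$. Note that $\delta/P+1/Q\lesssim H^{-10}$. Hence, for large $C_1$, a rational vector of size $O(\delta/P+1/Q)$ with denominator at most $(2H)^4$ is zero.

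Two edges joining the same $q$ and $r$ would therefore give $\bj/k=\bi/l$. Then $k\mid\bj$, so $\bj=\mathbf0$ and $\bw=\bw'$. Thus the graph is simple. Likewise, going around a $4$-cycle with vertices $r,q',r',q$ gives
$$\frac{\bj}k+\frac{\bi'}{l'}+\frac{\bj'}{k'}+\frac{\bi}l=\mathbf0.$$
Since $k$ is coprime to $l$ and $l'$, we get $k\mid k'\bj$, which leaves at most $4\gcd(k,k')^2$ values of $\bj$. For fixed $r,r',q$, different $q'$ give different $\bj$. So the number of common neighbors of $r$ and $r'$ is
$$\ll\min\{\gcd(k,k')^2,H\}\leq H^{1/2}\gcd(k,k'),$$
and this also holds for $r=r'$. By the divisor bound, $\sum_{k'<2H}\gcd(k,k')\ll H^{11/10}$. If the graph has $n$ edges, Cauchy--Schwarz now gives
$$n^2\leq n_1\sum_q\deg(q)^2\ll n_1n_2H^{8/5}.$$
Hence $n\ll(n_1+n_2)H^{4/5}$. Summing over $O(R^2/H^2)$ squares covering $[0,1)^2$, and then over the classes, gives the required count.
\end{proof}

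\begin{lemma}\label{lem:large}
There is an absolute constant $c>0$ such that, for $H\geq\Lambda^{1/10}$ and $t>0$,
$$\sum_{(q,r)\text{ of type }(H,1)}|\{\x\in\T^2:\|\Phi_{q,r}(\x)\|\leq t\}|\lesssim NH^2(t+1/H)^c.$$
\end{lemma}
\begin{proof}
By \eqref{eq:count} we may assume $t\leq1$. We use the classical estimate
\begin{equation}\label{eq:zeta}
\Big|\frac1{2H}\sum_{n\leq2H}n^{i\xi}\Big|\ll\frac1{1+|\xi|}+H^{-c_0}\qquad(|\xi|\leq H^{21}),
\end{equation}
where $c_0>0$ is absolute. To obtain it, discard $n<\sqrt H$ and split the rest into ranges $n\sim Z$. If $1\leq|\xi|\leq Z$, the Kusmin--Landau inequality \cite[Theorem 2.1]{GK91} bounds such a sum by $O(Z/|\xi|)$. If $Z<|\xi|\leq Z^{42}$, choose $2\leq j\leq43$ with $Z^{-3/2}<\beta:=|\xi|Z^{-j}\leq Z^{-1/2}$. Van der Corput's $j$th derivative test \cite[Theorems 5.9, 5.11, 5.13]{Tit86} gives the bound $O(Z\beta^{1/(2^j-2)}+Z^{1-2^{2-j}}\beta^{-1/(2^j-2)})$, which saves a fixed power of $Z$.

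Fix an integer $s\geq21/c_0$. Let $g_1,h_1,\dots,g_s,h_s$ be independent and uniform on $\{1,\dots,2H\}$. By \eqref{eq:zeta}, the characteristic function of $\sum_i\log(g_i/h_i)$ has bounded $L^1$ norm on $[-H^{21},H^{21}]$. Majorizing intervals of length $H^{-21}$ by Fej\'er kernels, we get
\begin{equation}\label{eq:concentration}
\Prob\Big(\sum_{i\leq s}\log(g_i/h_i)\in I\Big)\ll|I|+H^{-21}\quad\text{for every interval }I.
\end{equation}

Let $\lambda_n$, for $n\in\cQ\cup\cR$, be any real numbers with $|\lambda_n-n|\leq L$. Consider the graph whose edges are the pairs of type $(H,1)$ satisfying
\begin{equation}\label{eq:relation}
|\log(\lambda_r/\lambda_q)-\log(k/l)|\leq C_2\sqrt t/Q,
\end{equation}
where $C_2$ is a large constant. Suppose that it has $\epsilon NH^2>0$ edges. It contains a subgraph of minimum degree at least $\epsilon H^2$, so some vertex $n_0$ starts at least $(\epsilon H^2)^s$ walks of length $s$. Record each step by the corresponding $(k,l)$ or $(l,k)$. A given record comes from $O(\Delta^s)$ walks. For a walk ending at $n$, the sum of the logarithms of the recorded ratios is $\log(\lambda_n/\lambda_{n_0})+O(\sqrt t/Q)$. Since $N\leq2R$ and $N\lesssim\Lambda^2\leq H^{20}$, \eqref{eq:concentration} gives
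\begin{equation}\label{eq:density}
\epsilon^s\lesssim N(\sqrt t/Q+H^{-21})\lesssim\sqrt t+1/H.
\end{equation}

Let $Z_{q,r}$ be the set in the statement, and put $h=1/\lceil48LH\rceil$. Cutting each horizontal circle into segments of length $h$ and applying Cauchy--Schwarz, we find
$$|Z_{q,r}|^2\leq\frac2h\int_0^h|Z_{q,r}\cap(Z_{q,r}-(v,0))|\,dv.$$
Fix $\x$ and $v\in[h\sqrt t,h]$, and let $\lambda_n$ be the first coordinate of $(F_n(\x+(v,0))-F_n(\x))/v$. Suppose that $\x$ and $\x+(v,0)$ both lie in $Z_{q,r}$. As $\Phi_{q,r}$ is $12LH$-Lipschitz, its increment between these points has size at most $\frac14$, and hence at most $2t$. Thus $|k\lambda_q-l\lambda_r|\leq2t/v\ll H\sqrt t$, which implies \eqref{eq:relation}. Using \eqref{eq:density} for these $v$, and \eqref{eq:count} for $v<h\sqrt t$, we obtain
$$\sum|Z_{q,r}|^2\lesssim NH^2(t+1/H)^{1/(2s)}.$$
Another application of Cauchy--Schwarz proves the lemma with $c=1/(4s)$.
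\end{proof}

We can now sum over all types. Put $\epsilon_q:=\psi(q)/q+1/q^2$.

\begin{lemma}\label{lem:key}
There is a set $\cE$ of pairs, which depends on the shifts only through $L$, such that
\begin{gather}
\sum_{r\in\cR}\Big|A_r\cap\bigcup_{q:\,(q,r)\in\cE}A_q\Big|\ll\frac VK,\label{eq:deleted}\\
\sum_{(q,r)\notin\cE}(|A_q\cap A_r|-m_qm_r)^+\ll V\sqrt{\frac{1+V}\Delta}\log^2K+\sum_{(q,r)}\epsilon_qm_r.\label{eq:cross}
\end{gather}
If the blocks are identical and $\eta=0$, then also
\begin{equation}\label{eq:same}
\sum_{(q,r)\notin\cE}D_{q,r}^+\ll V\log^2K.
\end{equation}
\end{lemma}
\begin{proof}
Let $D(H,T)$ be the sum of $D_{q,r}^+$ over the pairs of type $(H,T)$. We have $|\Gamma-16a^2b^2|\ll ab\theta+\theta^2$. When $T\geq2$, Lemma \ref{lem:size} can be applied to $\Gamma$, and to the positive and negative parts of $\Gamma-16a^2b^2$. Therefore
\begin{equation}\label{eq:D}
D_{q,r}^+\ll\frac{ab\theta+\theta^2}T\quad\text{for all }T,\qquad D_{q,r}^+\ll\frac{a^2b^2}T\quad\text{for }T\geq2.
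\end{equation}
By \eqref{eq:radii} and \eqref{eq:count}, the sum of $\theta^2/T$ over one type is $O(V/\Delta)$, and the sum of $a^2b^2$ over all pairs is $O(V^2+V)$. So Cauchy--Schwarz gives
\begin{equation}\label{eq:onetype}
D(H,T)\ll V\sqrt{(1+V)/\Delta}.
\end{equation}
If the blocks are identical and $\eta=0$, then $ab\theta\ll\sigma^2/H^2$ by \eqref{eq:theta}, and \eqref{eq:onetype} improves to $D(H,T)\ll V$.

Each type contains $\lesssim N\min\{H^2T,\Lambda^2\}$ pairs. Hence
$$D(H,T)\lesssim\begin{cases}V\Lambda/(HT)&\text{if }H\geq\Lambda,\\VH/(\Lambda\sqrt T)&\text{if }H<\Lambda,\ T\geq2,\\V(H/\Lambda+1/H)^c&\text{if }\Lambda^{1/10}<H<\Lambda,\ T=1.\end{cases}$$
The first two lines follow from \eqref{eq:radii} and the respective bounds in \eqref{eq:D}. The third follows from Lemma \ref{lem:large}, because in that range $\Gamma\lesssim\sigma^2/H^2$ and $\Gamma$ is supported on $\|\z\|\lesssim H/\Lambda$.

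Let $C\geq C_1$ be a large constant. Call a type \emph{critical} if $T\leq K^C$ and either $H\leq K^C$ or $K^{-C}\leq H/\Lambda\leq K^C$. Let $\cE$ consist of the pairs whose type is not critical and satisfies $T=1$ and $H\leq\Lambda^{1/10}$. For large $C$, Lemma \ref{lem:small} gives \eqref{eq:deleted}. Summing the three bounds above as geometric series shows that the other noncritical types contribute $O(V/K)$ to $\sum D_{q,r}^+$. There are $O(\log^2K)$ critical types, and for these we use \eqref{eq:onetype} or its improvement. This proves \eqref{eq:same}, and in general bounds $\sum_{(q,r)\notin\cE}D_{q,r}^+$ by the first term on the right of \eqref{eq:cross}.

Finally, with $\eta=\eta_0$, Lemma \ref{lem:overlap} and \eqref{eq:radii} give
$$(|A_q\cap A_r|-m_qm_r)^+\ll D_{q,r}^++\frac{\sigma\sigma'\omega}{\sqrt R}+\frac{\omega^2}R+\epsilon_qm_r.$$
By \eqref{eq:count} and Cauchy--Schwarz, the two middle terms sum to $O(V^{3/2}\Delta^{-1/2}+V/\Delta)$. This proves \eqref{eq:cross}.
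\end{proof}

The deleted sets are controlled only in $L^1$, so we use a truncated second moment. For $M\geq2$, let
$$\phi(z)=\phi_M(z):=\begin{cases}z^2&\text{if }|z|\leq M,\\2M|z|-M^2&\text{if }|z|>M.\end{cases}$$
This function is convex and satisfies $\phi(nz)\leq n^2\phi(z)$ for $n\geq1$. In particular,
\begin{equation}\label{eq:phi}
\phi(z_1+\dots+z_n)\leq n\sum_{i\leq n}\phi(z_i),\qquad\phi(z+z')\leq2z^2+4M|z'|.
\end{equation}
For a finite set $\cQ$ of denominators, put $S_\cQ=\sum_{q\in\cQ}1_{A_q}$ and $\Psi_\cQ=\sum_{q\in\cQ}m_q$.

\begin{lemma}\label{lem:block}
Let $(\cQ,\sigma)$ be a block on which $\psi>\sigma/2$. For $M\geq2+2\Psi_\cQ$,
$$\int_{\T^2}\phi(S_\cQ-\Psi_\cQ)\ll\Psi_\cQ\log^2M.$$
\end{lemma}
\begin{proof}
Consider any events $E_q$ and numbers $\mu_q\geq0$ indexed by $\cQ$, and put $S=\sum1_{E_q}$ and $\mu=\sum\mu_q$. Delete from each $E_r$ the events $E_q$ with $(q,r)\in\cE$, and let $S'$ be the sum of the indicators of the resulting events. Expanding the square gives
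\begin{equation}\label{eq:expand}
\E(S'-\mu)^2\leq\E S'+2\sum_{(q,r)\notin\cE}(\Prob(E_q\cap E_r)-\mu_q\mu_r)^++2\mu(\mu-\E S').
\end{equation}
Also, by \eqref{eq:phi},
\begin{equation}\label{eq:restore}
\E\phi(S-\mu)\leq2\E(S'-\mu)^2+4M\E(S-S').
\end{equation}
If $\Psi_\cQ\leq4$, take $E_q=A_q$ and $\mu_q=m_q$. The lemma then follows from \eqref{eq:deleted} and \eqref{eq:cross} with $K=M$, since $V\leq2\Psi_\cQ\leq8$ and $\sum_{q\sim Q}\epsilon_q\ll1$.

Suppose that $\Psi_\cQ>4$, so that $\sigma>\rho:=Q^{-1/2}$. As in \cite{KZ22}, we freeze the shifts on small squares. Let
$$\psi_-=(\psi-L\rho)^+,\qquad\psi_+=\min\{\psi+L\rho,\tfrac12\},$$
and let $\tilde\psi$ be either of these functions. Let $W$ be the Fej\'er kernel on $\R$ with $\hat W(\xi)=(1-\rho|\xi|)^+$. Choose $\x$ uniformly from $\T^2$, and choose $\bv\in\R^2$ independently with density $W(v_1)W(v_2)$. Let $E_q$ be the event $\|F_q(\x)+q\bv\|<\tilde\psi(q)$. Its probability is exactly $\mu_q:=4\tilde\psi(q)^2$, because $\hat W$ vanishes at the nonzero multiples of $q$.

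For fixed $\bv$, these events are the sets $A_q$ for $\tilde\psi$ and the $L$-Lipschitz shifts $\y_q-q\bv$. Lemma \ref{lem:key} applies to them with $\eta=0$, $K=4L^2M$, and $\min\{2L\sigma,\frac12\}$ in place of $\sigma$. The set $\cE$ does not depend on $\bv$. Write $D_{q,r}(\bv)$ for the corresponding value of $D_{q,r}$.

We claim that, with $(a,b)=(\tilde\psi(q),\tilde\psi(r))$ and uniformly in $u,w\in\R$,
\begin{equation}\label{eq:frozen}
\begin{split}
&\int W(v)f_a(u+qv)f_b(w+rv)\,dv\\
&\qquad=\int W(v)\gamma(ku-lw+(kq-lr)v)\,dv+O(1/Q).
\end{split}
\end{equation}
The left side equals $\sum_{k',l'}\hat f_a(k')\hat f_b(l')\hat W(k'q-l'r)e(k'u-l'w)$. By \eqref{eq:gamma}, the multiples of $(k,l)$ give the integral on the right. Any other nonzero term has $n:=k'l-kl'\neq0$ and $|k'q-l'r|<\sqrt Q$. Now
$$nq=l(k'q-l'r)-l'(kq-lr),$$
and $l\sqrt Q\leq q/2$ by \eqref{eq:dirichlet}. So $J\neq0$, $|l'|\geq|n|Q/(2J)$ and $|k'|\geq|l'|/2$. For each $n$ there are at most $1+2\sqrt Q/J$ such terms. Since $J\ll\sqrt Q$, their total size is $\ll(1+\sqrt Q/J)J^2/Q^2\ll1/Q$, proving the claim.

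Apply \eqref{eq:frozen} in both coordinates and integrate over $\x$. The mean over $\x$ of the main term for one coordinate is $O(\sigma^2)$ if $T\geq2$, by Lemma \ref{lem:size}. It is $O(\sigma^2+\sigma/H)$ if $T=1$, by \eqref{eq:theta}. As $1/Q<\sigma^2$, a pair of type $(H,T)$ therefore satisfies
$$\Prob(E_q\cap E_r)=\mu_q\mu_r+\E D_{q,r}(\bv)+O\Big(\frac{\sigma^2}Q+\frac{\sigma}{HQ}1_{T=1}\Big).$$
Here $H\ll\sqrt Q$. By \eqref{eq:count}, the error terms sum to $O((\sigma^2+\sigma\rho)\#\cQ)=O(\Psi_\cQ)$. Inserting \eqref{eq:deleted} and \eqref{eq:same} into \eqref{eq:expand} and \eqref{eq:restore}, we get $\E\phi(S-\mu)\ll\Psi_\cQ\log^2M$. Also $|\mu-\Psi_\cQ|\ll\sigma\rho\#\cQ\ll\Psi_\cQ^{1/2}$. Hence the counting functions $S_\pm$ belonging to $\psi_\pm$ satisfy
$$\E\phi(S_\pm-\Psi_\cQ)\ll\Psi_\cQ\log^2M.$$
The event $|\bv|\leq\rho$ has probability $\gg1$, and on it $S_-\leq S_\cQ(\x+\bv)\leq S_+$ almost surely. Since $\x+\bv$ is uniform on $\T^2$ for each $\bv$, the lemma follows.
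\end{proof}

\begin{lemma}\label{lem:moment}
For every finite set $\cQ$ of denominators and every $M\geq2+2\Psi_\cQ$,
$$\int_{\T^2}\phi(S_\cQ-\Psi_\cQ)\ll\Psi_\cQ\log^4M.$$
\end{lemma}
\begin{proof}
Discard the $q$ with $\psi(q)=0$. Divide the rest into blocks by the conditions $q\sim2^u$ and $2^{-w-1}<\psi(q)\leq2^{-w}$. Color each block by $(u,w)$ modulo $\lceil2\log_2M\rceil$. There are $O(\log^2M)$ colors, so by \eqref{eq:phi} it suffices to prove the bound $\Psi_\cQ\log^2M$ when all blocks have the same color. Any two distinct blocks then have $\Delta\geq M^2$. Write $S,\Psi$ for $S_\cQ,\Psi_\cQ$, and $S_j,\Psi_j$ for the corresponding quantities of the $j$th block. Splitting at $q=M$ and using Cauchy--Schwarz gives $\sum_{q\in\cQ}\epsilon_q\ll\log M$.

Apply Lemma \ref{lem:key} with $K=\Delta M$ to every two distinct blocks $i,j$, in both orders if they have the same scale. Here $V\leq\Psi_i+\Psi_j$, and for a given $i$ there are $O(d)$ blocks $j$ with $\Delta=2^d$. Since $1+V\leq\Delta^{1/2}$, the right sides of \eqref{eq:cross} sum to $O(\Psi\log M)$. The right sides of \eqref{eq:deleted} sum to $O(\Psi/M)$.

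Delete from each $A_r$ all the corresponding sets in \eqref{eq:deleted}, and let $S_j'$ be the resulting counting function of block $j$. By Lemma \ref{lem:block} and \eqref{eq:phi},
$$\sum_j\int\phi(S_j'-\Psi_j)\ll\Psi\log^2M.$$
Put $U_j=\min\{S_j',M\}$ and $U=\sum U_j$. Since $\Psi_j\leq M/2$, both $(U_j-\Psi_j)^2$ and $\frac M2(S_j'-U_j)$ are at most $\phi(S_j'-\Psi_j)$. Therefore
\begin{equation}\label{eq:truncate}
\sum_j\int(U_j-\Psi_j)^2+M\int(S-U)\ll\Psi\log^2M.
\end{equation}
Now expand
\begin{align*}
\int(U-\Psi)^2={}&\sum_j\int(U_j-\Psi_j)^2+\sum_{i\neq j}\Big(\int U_iU_j-\Psi_i\Psi_j\Big)\\
&+2\sum_{i\neq j}\Psi_i\Big(\Psi_j-\int U_j\Big).
\end{align*}
The second sum is at most $O(\Psi\log M)$, by $U_iU_j\leq S_i'S_j'$ and \eqref{eq:cross}. By Lemma \ref{lem:size} and \eqref{eq:truncate},
$$\sum_j\Big|\Psi_j-\int U_j\Big|\ll\sum_{q\in\cQ}\epsilon_q+\int(S-U)\ll\log^2M.$$
So $\int(U-\Psi)^2\ll\Psi\log^2M$, and \eqref{eq:phi} and \eqref{eq:truncate} complete the proof.
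\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Psi(X)$ is bounded, apply Lemma \ref{lem:size} and the Borel--Cantelli lemma. Otherwise we use the usual dyadic argument (cf.\ \cite[Lemma 1.5]{Har98}). For a bounded interval $I\subset(0,\infty)$, put
$$Z_I=\sum_{q:\,\Psi(q)\in I}(1_{A_q}-m_q).$$
Given $s\in\N$, take $M=2^{s+2}$ and let $I$ run over the intervals $(j2^i,(j+1)2^i]\subseteq(0,2^s]$ with integers $i,j\geq0$. Lemma \ref{lem:moment} gives $\int\sum_I\phi(Z_I)\ll2^ss^5$. By Borel--Cantelli, almost every $\x$ satisfies $\sum_I\phi(Z_I)\leq2^ss^7$ for all large $s$.

For each positive integer $n\leq2^s$, the interval $(0,n]$ is a disjoint union of at most $s+1$ of these intervals. Hence \eqref{eq:phi} gives $\phi(Z_{(0,n]})\leq(s+1)2^ss^7<M^2$ for large $s$, and so $|Z_{(0,n]}|\ll2^{s/2}s^4$. If $n-1<\Psi(X)\leq n$, the count in the theorem lies between the counts belonging to $(0,n-1]$ and $(0,n]$. Since $m_q\leq1$, both are $n+O(n^{1/2}\log^4n)$.
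\end{proof}

\section{Proof of Theorem \ref{thm:sobolev}}

We may assume that $1<p<2$, that $\psi\leq\frac12$, and, by reflection, that the shifts are periodic. In this section, implied constants depend only on $p$ and $\sup_q\|\nabla\y_q\|_{L^p}$. We use the Lipschitz truncation of Sobolev functions (see \cite[Section 6.6]{EG15}): for every $L\geq1$ there is a periodic $L$-Lipschitz map $\z_q$ that equals $\y_q$ outside a set of measure $O(L^{-p})$.

Taking $L=q/2$ and using Lemma \ref{lem:size}, we get $|A_q|\ll\psi(q)^2+q^{-p}$. The convergence case follows from Borel--Cantelli.

Suppose that the series diverges. Discarding a convergent subseries, we may assume that $\psi(q)^2\geq q^{-(1+p)/2}$ on the support of $\psi$. Then $q^p\psi(q)^2\to\infty$ along the support. Now fix $L$ independently of $q$, and put
$$h_q=\y_q-\z_q,\qquad A_q'=\{\x\in\T^2:\|q\x-\z_q(\x)\|<\psi(q)/2\}.$$
The gradient of $h_q$ vanishes almost everywhere on $\{h_q=0\}$, so $\int|\nabla h_q|^p\ll1$.

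Cut $\T^2$ into squares $I$ of side $1/q$. Call $I$ \emph{good} if $h_q$ vanishes on at least half of $I$ and $\int_I|\nabla h_q|^p\leq L^pq^{-2}$. All but $O(q^2L^{-p})$ squares are good. For $q\geq2L$, Lemma \ref{lem:size} gives $|A_q'\cap I|\ll\psi(q)^2/q^2$ for every square.

On a good square, the Sobolev--Poincar\'e inequality gives $\|h_q\|_{L^{p^*}(I)}\ll\|\nabla h_q\|_{L^p(I)}$ with $p^*=2p/(2-p)$. By Chebyshev's inequality,
$$|\{\x\in I:|h_q(\x)|\geq\psi(q)/2\}|\ll\Big(\frac{L^p}{q^2\psi(q)^p}\Big)^{\frac2{2-p}}=\frac{\psi(q)^2}{q^2}\Big(\frac{L^p}{q^p\psi(q)^2}\Big)^{\frac2{2-p}}.$$
Every point of $A_q'\setminus A_q$ has $|h_q|\geq\psi(q)/2$. Hence $|A_q'\setminus A_q|\ll L^{-p}\psi(q)^2$ for all large $q$.

Let $B$ be the set of points that lie in only finitely many $A_q$. By Theorem \ref{thm:main} applied to the sets $A_q'$,
$$\frac{\sum_{q\leq X}1_{A_q'\setminus A_q}}{\sum_{q\leq X}\psi(q)^2}\longrightarrow1\quad\text{almost everywhere on }B.$$
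Fatou's lemma gives $|B|\ll L^{-p}$. Letting $L\to\infty$ shows that $B$ is null.\qed

\section{Proof of Theorem \ref{thm:sharp}}

In each construction, $\psi(q)$ and $\y_q$ are zero wherever they are not specified.

(a) For $q\geq4$, take $\psi(q)=(q\log q)^{-1/2}$. If $\bu=q\x-\p$ satisfies $0<|\bu|<\psi(q)$ for some $\p\in\Z^2$, put $\y_q(\x)=\bu-\psi(q)\bu/|\bu|$. This map is bounded, and locally Lipschitz away from finitely many points. Its gradient is $O(q\psi(q)/|\bu|)$ on these boxes. So $\y_q\in W^{1,1}$ and $\|\nabla\y_q\|_{L^1}\ll q\psi(q)^2\to0$. However, $\|q\x-\y_q(\x)\|\geq\psi(q)$ almost everywhere.

(b) For $n\geq2$, choose disjoint intervals $[q_n,q_n+n)$ of integers on which $L_q\geq n$. On the $n$th interval, put $\psi(q)=1/n$ and $\y_q(\x)=(q-q_n)\x$. Then $\sum\psi(q)^2=\sum1/n$ diverges. All the sets $A_q$ of the $n$th interval coincide and have measure $4/n^2$, so their limsup is null.

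(c) We adapt the construction of Duffin and Schaeffer \cite{DS41}. Divide the integers $k\geq3$ into finite intervals $I_2,I_3,\dots$ with $\sum_{k\in I_n}1/(k\log k)\geq n^2$. Let $\xi_n$ be a large common multiple of the elements of $I_n$. Let $g_k$ be the continuous $1$-periodic function with $g_k(u)=u$ on $[0,1-1/\log k]$ that is affine on the rest of $[0,1]$. For $k\in I_n$ and integers $1\leq a\leq k/\log k$, put
$$q=\frac{\xi_n}k+a,\qquad\psi(q)=\frac1{nk},\qquad\y_q(\x)=\frac1k\big(g_k(kax_1),g_k(kax_2)\big).$$
These denominators are distinct if $\xi_n$ grows quickly enough, and $\sum\psi(q)^2=\infty$ by the choice of $I_n$. Since $g_k$ is $(\log k)$-Lipschitz,
$$|\y_q(\x)-\y_q(\x')|\leq\min\{1/k,\ k|\x-\x'|\}\leq|\x-\x'|^{1/2}.$$

Outside a finite union $G_q$ of strips, of total area at most $2/\log k$, we have $k(q\x-\y_q(\x))\equiv\xi_n\x\pmod{\Z^2}$. Therefore $A_q\setminus G_q\subseteq\{\x:\|\xi_n\x\|<1/n\}$, a set of measure $4/n^2$. The strips and the maps $\y_q$ depend only on $k$ and $a$. So, for large $\xi_n$, covering the strips by squares of side $1/q$ and using Lemma \ref{lem:size} gives $|A_q\cap G_q|\ll\psi(q)^2/\log k$ with an absolute constant. Thus
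$$\sum_n\frac4{n^2}+\sum_q|A_q\cap G_q|\ll1+\sum_{k\geq3}\frac1{k\log^2k}<\infty,$$
and Borel--Cantelli gives $|\scrA_{1,2}(\psi,Y)|=0$.\qed

\begin{thebibliography}{AHR26}
\bibitem[AHR26]{AHR26} D. Allen, M. Hauke-Treuer and F. A. Ram\'irez, \emph{The inhomogeneous Khintchine theorem in dimension two}, arXiv:2605.19582.
\bibitem[AR23]{AR23} D. Allen and F. A. Ram\'irez, \emph{Independence inheritance and Diophantine approximation for systems of linear forms}, Int. Math. Res. Not. IMRN (2023).
\bibitem[BBV13]{BBV13} D. Badziahin, V. Beresnevich and S. Velani, \emph{Inhomogeneous theory of dual Diophantine approximation on manifolds}, Adv. Math. 232 (2013), 1--35.
\bibitem[DS41]{DS41} R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.
\bibitem[EG15]{EG15} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, revised ed., CRC Press, 2015.
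\bibitem[Gal65]{Gal65} P. X. Gallagher, \emph{Metric simultaneous diophantine approximation II}, Mathematika 12 (1965), 123--127.
\bibitem[GK91]{GK91} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge Univ. Press, 1991.
\bibitem[Har98]{Har98} G. Harman, \emph{Metric number theory}, Oxford Univ. Press, 1998.
\bibitem[HR]{HR} M. Hauke and F. A. Ram\'irez, \emph{The Duffin--Schaeffer conjecture with a moving target}, Discrete Anal., to appear.
\bibitem[Khi26]{Khi26} A. Khintchine, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Math. Z. 24 (1926), 706--714.
\bibitem[Kim26]{Kim26} S. Kim, \emph{Khintchine's theorem for inhomogeneous simultaneous approximation with polynomial decay}, arXiv:2604.22689.
\bibitem[KST54]{KST54} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, \emph{On a problem of K. Zarankiewicz}, Colloq. Math. 3 (1954), 50--57.
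\bibitem[KZ22]{KZ22} D. Kleinbock and J. Zheng, \emph{Dynamical Borel--Cantelli lemma for recurrence under Lipschitz twists}, arXiv:2205.12366.
\bibitem[MR25]{MR25} G. Michaud and F. A. Ram\'irez, \emph{Toward Khintchine's theorem with a moving target: extra divergence or finitely centered target}, arXiv:2506.04187.
\bibitem[Ram17]{Ram17} F. A. Ram\'irez, \emph{Counterexamples, covering systems, and zero-one laws for inhomogeneous approximation}, Int. J. Number Theory 13 (2017), 633--654.
\bibitem[Sch64]{Sch64} W. M. Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. 110 (1964), 493--518.
\bibitem[Sz\"u58]{Szu58} P. Sz\"usz, \emph{\"Uber die metrische Theorie der Diophantischen Approximation}, Acta Math. Acad. Sci. Hungar. 9 (1958), 177--193.
\bibitem[Tit86]{Tit86} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press, 1986.
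\bibitem[Yu21]{Yu21} H. Yu, \emph{On the metric theory of inhomogeneous Diophantine approximation: an Erd\H{o}s--Vaaler type result}, J. Number Theory 224 (2021), 243--273.
\end{thebibliography}

\end{document}
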